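# Maximum weight matchings are local on every bounded-degree graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of a graph of maximum degree $D$ independent, identically distributed weights. For a class of laws that includes the exponential and Gaussian laws, we prove that the maximum weight matching has exponential decay of correlations, uniformly over all such graphs. The boundary condition may be chosen after seeing the weights. For a larger class, which includes the uniform law on $[0,1]$ and all gamma and lognormal laws, we prove uniform decay without a rate. This proves a conjecture of Lam and Sen for these laws. It follows that every infinite bounded-degree graph has almost surely exactly one ground state, and that the optimal weight satisfies a central limit theorem on arbitrary bounded-degree graphs. The main step uses Edmonds' blossom duality to show that deleting a vertex changes the optimum along a path whose length has an exponential tail.

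## 1. Introduction

Fix $D\ge2$. All graphs are simple and have maximum degree at most $D$. Edge weights $w(e)$ are i.i.d. with distribution function $F$, which has no atom in $(0,\infty)$. For a finite graph $G$, let $W(G)$ be the maximum weight of a matching. Let $M(G)$ be the almost surely unique optimal matching that uses only edges of positive weight. This is the ground state of the disordered monomer–dimer model.

The rest of a graph acts on a ball by matching some boundary vertices to the outside, which in effect deletes them. Correlation decay is therefore measured by
$$
\varrho_F(r)=\sup_{G,e}\ \mathbb P\Big(\exists A\subseteq\{v:\operatorname{dist}(v,e)\ge r\}:\ e\in M(G)\,\triangle\,M(G-A)\Big),
$$
where the supremum is over finite graphs $G$ and their edges $e$. The set $A$ may depend on the weights.

At positive temperature the model has no phase transition on any bounded-degree graph [7], but the estimates degenerate as the temperature tends to zero. Lam and Sen [11, Question 1.2] conjectured that $\varrho_F(r)\to0$ for every $D$ and every continuous law on $[0,\infty)$. Their formulation takes $G$ to be the ball of radius $r$ around $e$.

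### Previous results

- Gamarnik, Nowicki and Swirszcz [6] proved correlation decay for exponential weights on regular trees and Poisson Galton–Watson trees.
- Kang and Liu [9], following [5], proved it without a rate on unimodular Galton–Watson trees, for a broad class of continuous laws.
- For exponential weights, Lam and Sen [11] proved exponential decay when the ball is a tree, and the bound $O(\log r/r)$ when $D\le3$.
- Krishnan and Ray [10] proved, for a class of laws including the Gaussian, that ground states on tori converge to a unique limit on $\mathbb Z^d$. They deduced a central limit theorem on tori. Their argument uses translation invariance, gives no rate, and concerns ground states that arise as such limits.
- Jing, Lam and Sen [8] used the tree estimate of [11] to prove central limit theorems for exponential weights on graphs of large girth and on random graphs with prescribed degrees.

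To our knowledge, decay under arbitrary boundary conditions was open even for exponential weights on the square lattice.

### Results

Assume that $F(0)<1$ and that the law has a density $f$ on $(0,\infty)$. Nothing is assumed about how the mass on $(-\infty,0]$ is distributed. Call $F$ **regular** if there is $K\ge1$ such that:

- **(R1)** $f\le K$, and $f(t)\le Kf(s)$ whenever $0<s\le t$;
- **(R2)** either $F(0)>0$, or $F(0)=0$ and $f(s)\le Kf(t)$ whenever $0<s\le t\le s+2$.

All exponential, Gaussian, Laplace and Cauchy laws are regular. So is the uniform law on any interval containing $0$ in its interior.

**Theorem 1.** *Let $F$ be regular. There are $c,C>0$, depending only on $F$ and $D$, such that:*

*(a) for every finite graph $G$, vertex $o$ and $n\ge1$,*
$$\mathbb P\big(|M(G)\,\triangle\,M(G-o)|\ge n\big)\le Ce^{-cn};$$

*(b) $\varrho_F(r)\le Ce^{-cr}$ for every $r\ge1$.*

Call $F$ **admissible** if for every $\varepsilon>0$ there is $K_\varepsilon$ such that $f(t)\le K_\varepsilon f(s)$ whenever $\varepsilon\le s\le t$. Regular laws are admissible. So are laws with a nonincreasing density on $(0,\infty)$, such as the uniform law on $[0,1]$. So are laws whose density on $(0,\infty)$ is positive, continuous and eventually nonincreasing, such as the gamma, Weibull and lognormal laws.

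**Theorem 2.** *If $F$ is admissible, then $\varrho_F(r)\to0$ as $r\to\infty$.*

A *ground state* of an infinite graph is a matching of positive edges whose weight cannot be increased by changing finitely many edges.

**Corollary 3.** *Let $F$ be admissible.*

*(a) Every countable graph of bounded degree has almost surely exactly one ground state. It is the limit of the optimal matchings along every exhaustion by finite subgraphs.*

*(b) If finite rooted graphs of maximum degree at most $D$ converge locally in law, then their optimal matchings converge locally in law, jointly with the weights, to the ground state of the limit.*

*(c) If $\mathbb E\,w(e)_+^3<\infty$, then for any finite graphs $G_n$ of maximum degree at most $D$ with $|E(G_n)|\to\infty$,*
$$\frac{W(G_n)-\mathbb EW(G_n)}{\sqrt{\operatorname{Var}W(G_n)}}\ \Longrightarrow\ N(0,1).$$

*(d) Suppose $F$ is regular. Resampling any $k$ given weights changes at most $Ck$ edges of $M(G)$ in expectation. If $G$ has $n$ vertices, then with probability at least $1-1/n$ every edge has the same state in $M(G)$ as in the optimal matching of its ball of radius $C\log n$.*

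These results place no restriction on the graph beyond bounded degree. They do restrict the law. We do not prove the conjecture for inadmissible laws, such as singular laws or laws supported away from $0$.

### Method

The difference $M(G)\triangle M(G-o)$ is a path $P$ starting at $o$. We show, roughly, that $P$ is at most a constant times more likely to pass its $k$-th vertex than to stop there. This forces an exponential tail.

On a bipartite graph, changing the weights near the $k$-th vertex makes $P$ stop there. In general, odd cycles obstruct this, and we measure the obstruction by a number $\xi_k\ge0$. Edmonds' duality locates a later vertex at which $P$ can be stopped, together with an edge there that controls $\xi_k$ (Section 3). This gives a Gronwall inequality for the distribution of $\xi_k$, which reduces the problem to the case $\xi_k=0$ (Section 4).

Boundary conditions that depend on the weights require control of nearly optimal paths as well. We obtain this by a change of measure and a separation of scales (Sections 5 and 6).

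The bonus recursion comes from Aldous and Steele [2]. Comparing events by local modification is in the spirit of Aizenman and Grimmett [1]. Shifting all weights at a vertex is also used in [10]. Our nearly optimal paths are an analogue of Wästlund's "reasonable moves" [13].

## 2. The cavity path

Paths are self-avoiding, and $|\gamma|$ is the number of edges of $\gamma$. For a path $(p_0,p_1,\dots)$ we write $e_i=p_{i-1}p_i$. Constants $c,C$ depend only on $F$ and $D$.

We assume that the positive weights are linearly independent over $\mathbb Q$. This holds almost surely, also after each change of weights below. The auxiliary pendant edges of Section 3 are exempt, since their purpose is to create ties. We often use the following fact: if no edge of $M(G)$ leaves a vertex set, then $M(G)$ restricts to the optimal matching of the subgraph induced on that set.

The *bonus* of a vertex is $B(v;G)=W(G)-W(G-v)\ge0$. Considering the partner of $v$ gives
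$$
B(v;G)=\max\Big(0,\ \max_{u\sim v}\big(w(vu)-B(u;G-v)\big)\Big).\tag{1}
$$

Fix a root $o$. Every component of $M(G)\triangle M(G-o)$ contains $o$, since switching any other component would improve one of the two matchings. So this difference is a path, possibly trivial:
$$P=P(G)=(p_0=o,\ p_1,\dots,p_L).$$
We call it the *cavity path*. Its odd edges lie in $M(G)$ and its even edges lie in $M(G-o)$. By induction, $(p_i,\dots,p_L)$ is the cavity path of $p_i$ in $G-\{p_0,\dots,p_{i-1}\}$. The numbers
$$z_i=B\big(p_i;\,G-\{p_0,\dots,p_{i-1}\}\big)$$
therefore satisfy
$$
z_{i-1}+z_i=w(e_i),\qquad z_L=0,\qquad z_i>0\ \text{ for } i<L.\tag{2}
$$

Fix $\Lambda>0$ so large that $q=1-F(\Lambda)$ satisfies
$$
2D^2q^{1/2}\le e^{-1}.\tag{3}
$$
An edge is *light* if its weight is at most $\Lambda$, and *heavy* otherwise.

## 3. Where the cavity path can be stopped

This section is deterministic, and we discard the edges of $G$ of non-positive weight. We use the following theorem of Edmonds [4]; see also [12, Chapters 25–26].

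**Edmonds' duality.** For a finite weighted graph there are numbers $y(v)\ge0$, a laminar family $\mathcal B$ of vertex sets of odd size, and numbers $\zeta_S>0$ for $S\in\mathcal B$, such that
$$
y(u)+y(v)+\sum_{S\ni u,v}\zeta_S\ge w(uv)\quad\text{for every edge }uv,\tag{4}
$$
and $\sum_v y(v)+\sum_S\zeta_S(|S|-1)/2$ equals the optimal weight. Laminar means that any two sets are nested or disjoint.

By complementary slackness, every optimal matching has equality in (4) on its edges, covers every vertex with $y(v)>0$, and matches all but one vertex of each $S\in\mathcal B$ inside $S$.

Let $\hat G$ be $G$ with a new leaf $p_{-1}$ joined to $o$ by an edge $e_0$ of weight $z_0$. Then $W(\hat G)=W(G)$, and both
$$M_0=M(G-o)\cup\{e_0\}\qquad\text{and}\qquad M_1=M(G)$$
are optimal in $\hat G$. Their difference is $\hat P=(p_{-1},p_0,\dots,p_L)$. For $1\le k\le L$ define
$$
\xi_k=\xi_k(G)=z_k-B(p_k;\hat G).
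$$

For a path $\gamma=(p_0,\dots,p_j)$ from $o$ with $j\ge 1$, let $G_\gamma$ be $G$ with every edge at $p_j$ deleted except $e_j$.

**Lemma 4.** *Let $1\le k\le L$. Then $0\le\xi_k\le w(e_k)$, and there is $j\in[k,L]$ with the following properties, where $\gamma=(p_0,\dots,p_j)$.*

*(i) If the weight of $e_j$ is replaced by $z_{j-1}$, then $P(G_\gamma)=\gamma$ and $\xi_k(G_\gamma)\le\xi_k$.*

*(ii) If $\xi_k=0$, then $j=k$. If $\xi_k>0$, then $j>k$, and some optimal matching of $\hat G-p_k$ contains an edge at $p_j$ that is not on $P$.*

*Proof.* Attach to $p_k$ a further leaf $p^*$, by an edge of weight $B(p_k;\hat G)$. This does not change the optimal weight. Let $N$ be an optimal matching of $\hat G-p_k$. Then $M_0$, $M_1$ and $N\cup\{p_kp^*\}$ are all optimal in the enlarged graph. Take a dual solution $(y,\mathcal B,\zeta)$ for this graph.

*Step 1: each $S\in\mathcal B$ that meets $\hat P$ meets it in a subpath of even length.* For $i=0,1$, let $b_i$ be the vertex of $S$ that $M_i$ does not match inside $S$. Any other vertex of $S$ lying on $\hat P$ has two path edges, both inside $S$. If $b_0=b_1$, it follows that $S$ contains no edge of $\hat P$ and that $S\cap\hat P\subseteq\{b_0\}$. Otherwise $S\cap\hat P$ is the subpath from $b_0$ to $b_1$. It begins with an edge of $M_1$ and ends with an edge of $M_0$, so its length is even.

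Say that $S$ *blocks* the index $i$ if $p_i\in S$ and the parity of $i$ is opposite to that of the end indices of this subpath. In that case $S$ also contains $p_{i-1}$ and $p_{i+1}$. Call $i$ *free* if no set blocks it.

*Step 2: for $0\le i\le L$,*
$$
z_i=y(p_i)+\sum_{S\text{ blocks }i}\zeta_S.\tag{5}
$$
For $i=L$ both sides vanish, because $L$ is free and one of $M_0,M_1$ misses $p_L$. A set contains both ends of $e_i$ if and only if it blocks one of $i-1$ and $i$, and it cannot block both. So equality in (4) for $e_i$, together with (2), gives (5) by downward induction.

Both $M_0$ and $M_1$ miss $p^*$. Thus $y(p^*)=0$, and by Step 1 any set containing $p^*$ is disjoint from $\hat P$. Equality in (4) for $p_kp^*$ gives $y(p_k)=B(p_k;\hat G)$. Hence
$$\xi_k=\sum_{S\text{ blocks }k}\zeta_S .$$
In particular $0\le\xi_k\le z_k\le w(e_k)$, and $\xi_k=0$ exactly when $k$ is free. We also see that $N$ matches $S\setminus\{p_k\}$ perfectly whenever $p_k\in S\in\mathcal B$.

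*Step 3: there is a free $j$ satisfying (ii).* If $\xi_k=0$, take $j=k$. Otherwise let $U$ be the maximal set of $\mathcal B$ containing $p_k$, and let $[i_-,i_+]$ be its interval of indices on $\hat P$.

Consider the sets of $\mathcal B$ that meet this subpath and whose end indices have parity opposite to $i_+$. All of them lie inside $U$. Add to them the singletons $\{p_i\}$ with $i\in[i_-,i_+]$ and $i\not\equiv i_+\pmod 2$. Call the maximal members of this laminar family *pieces*.

The pieces are disjoint, and an index in $[i_-,i_+]$ lying in no piece is free. By parity, such indices alternate with the pieces along the subpath, starting with $i_-$ and ending with $i_+$. Since $k$ is not free, $p_k$ lies in a piece $S_0$. From there on the subpath reads
$$S_0,\ p_{j_1},\ S_1,\ p_{j_2},\ \dots,\ S_{m-1},\ p_{j_m},\qquad j_m=i_+,$$
where $m\ge1$ and $j_1,\dots,j_m$ are free.

The matching $N$ covers each of $p_{j_1},\dots,p_{j_m}$ by an edge inside $U$. If such an edge lies on $P$, then it leaves one of $S_0,\dots,S_{m-1}$. But no edge of $N$ leaves $S_0$, and at most one leaves each other piece. So at most $m-1$ of these $m$ vertices are covered by edges of $P$. Let $j$ be the index of a remaining one.

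*Step 4: this $j$ satisfies (i).* By (5), $y(p_j)=z_j$. Lower both $w(e_j)$ and $y(p_j)$ by $z_j$, and delete the other edges at $p_j$. The new weight of $e_j$ is $z_{j-1}$. The inequalities (4) still hold, and the dual value is now $W(G)-z_j$.

Whichever of $M_0,M_1$ contains $e_j$ attains this value. So does the matching obtained from it by switching $e_0,\dots,e_j$, since the new weights of these edges have alternating sum zero by (2). Exactly one of these two optimal matchings contains $e_0$. Hence $P(G_\gamma)=\gamma$, and $z_0,\dots,z_{j-1}$ are unchanged.

If $j=k$, then $\xi_k(G_\gamma)=0$. If $j>k$, then by (4) every matching that misses $p_k$ has weight at most $W(G)-z_j-y(p_k)$. So the bonus of $p_k$ in $\hat G_\gamma$ is at least $y(p_k)=z_k-\xi_k$, which gives $\xi_k(G_\gamma)\le\xi_k$. ∎

## 4. Proof of Theorem 1(a)

In Sections 4–6, $F$ is regular. Let $\theta\in(1,2]$, to be chosen later. For a path $\gamma$ from $o$ with $|\gamma|\ge k\ge1$, put
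$$Y_k(\gamma)=\theta^{\,\#\{1\le i<k\,:\ e_i\text{ is light}\}}.$$
For $\eta\ge0$ define
$$
S_k(\eta)=\mathbb E\big[Y_k(P);\ L\ge k,\ \xi_k\le\eta\big],
$$
$$
V_k(\gamma,\eta)=\mathbb E\big[Y_k(\gamma);\ P(G_\gamma)=\gamma,\ \xi_k(G_\gamma)\le\eta\big].
$$

**Lemma 5.** *For $\eta\ge0$ and $h>0$,*
$$
S_k(0)\le DK\sum_{|\gamma|=k}V_k(\gamma,0),\tag{6}
$$
$$
S_k(\eta+h)-S_k(\eta)\le D^2K^2h\sum_{|\gamma|>k}V_k(\gamma,\eta+h).\tag{7}
$$

*Proof.* We prove (7) first. Fix $\gamma=(p_0,\dots,p_j)$ with $j>k$, and condition on the weights of all edges not incident to $p_j$. These determine $Y_k(\gamma)$. They also determine the set $X\subseteq(0,\infty)$ of weights of $e_j$ for which $P(G_\gamma)=\gamma$ and $\xi_k(G_\gamma)\le\eta+h$. Thus
$$V_k(\gamma,\eta+h)=\mathbb E\Big[Y_k(\gamma)\int_Xf\Big].$$

Let $e^+$ be either an edge $p_jp_{j+1}$ extending $\gamma$, or the symbol $\varnothing$. Let $g$ be an edge at $p_j$ other than $e_j$ and $e^+$. Let $\mathcal E(\gamma,e^+,g)$ be the event that:

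- $P$ begins with $\gamma$ followed by $e^+$, where $e^+=\varnothing$ means that $P=\gamma$;
- $z_{j-1}\in X$ and $\eta<\xi_k\le\eta+h$;
- $w(g)>0$, and $g$ belongs to an optimal matching of $\hat G-p_k$.

By Lemma 4, these events cover $\{L\ge k,\ \eta<\xi_k\le\eta+h\}$.

Put $t=w(e^+)-B(p_{j+1};G-V(\gamma))$, or $t=0$ if $e^+=\varnothing$. This quantity depends on neither $w(e_j)$ nor $w(g)$. On $\mathcal E(\gamma,e^+,g)$ we have $t=z_j\ge0$ and $w(e_j)-t=z_{j-1}\in X$. For each $t\ge0$, (R1) gives
$$\int_Xf(x+t)\,dx\le K\int_Xf .$$
So the conditional probability that $t\ge0$ and $w(e_j)-t\in X$ is at most $K\int_Xf$.

Now fix every weight except $w(g)$. On $\mathcal E(\gamma,e^+,g)$, the edge $g$ lies in neither $M(G)$ nor $M(G-o)$. These two matchings are therefore the optimal matchings of the corresponding graphs with $g$ deleted. So on this event $W(G)$ and the numbers $z_i$ do not depend on $w(g)$. Moreover, with $V(g)$ the set of ends of $g$,
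$$\xi_k=z_k-W(G)+w(g)+W\big(\hat G-p_k-V(g)\big).$$
Hence $w(g)$ is positive and confined to an interval of length $h$. This has probability at most $Kh$.

The conditional probability of $\mathcal E(\gamma,e^+,g)$ is thus at most $K^2h\int_Xf$. There are at most $D^2$ choices of $(e^+,g)$. Multiplying by $Y_k(\gamma)$, taking expectations and summing proves (7).

For (6), Lemma 4 gives $j=k$. The same argument applies without the edge $g$, and there are at most $D$ choices of $e^+$. ∎

The next lemma returns from $G_\gamma$ to $G$. Write $\gamma^+$ for the set consisting of $\gamma$ and its extensions by one edge.

**Lemma 6.** *There is $C_1\ge1$, depending only on $F$ and $D$, such that for $|\gamma|\ge k$,*
$$
V_k(\gamma,\eta)\le C_1\,\mathbb E\big[Y_k(P);\ P\in\gamma^+,\ \xi_k\le\eta\big].
$$

*Proof.* Let $j=|\gamma|$ and $u=p_j$. Let $\mathcal N$ be the set of neighbours of $u$ other than $p_{j-1}$. The weights of the edges from $u$ to $\mathcal N$ are independent of the weights of $G_\gamma$.

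If $F(0)>0$, these edges are all non-positive with probability at least $F(0)^D$. They then affect no optimum, so we can take $C_1=F(0)^{-D}$.

Suppose $F(0)=0$. By (R1), $F(1)>0$. At the cost of a factor $F(1)^{-D}$, restrict the expectation defining $V_k(\gamma,\eta)$ to the event that $w(uv)\le1$ for all $v\in\mathcal N$.

Let $z_i$, $M_0$ and $M_1$ now refer to $G_\gamma$. The matchings $M_0$ and $M_1$ cover the same subset $Q$ of $\mathcal N$. Put
$$t=\max\big(\{0\}\cup\{w(uv):v\in\mathcal N\setminus Q\}\big)\in[0,1].$$
On the edges of $\hat G_\gamma$, including $e_0$, define
$$w'(e)=w(e)+|e\cap Q|+t\,\mathbf 1\{e=e_j\}.$$
Leave the weights from $u$ to $\mathcal N$ unchanged.

Let $N$ be any matching of $\hat G$, and let $N^-$ be its part in $\hat G_\gamma$. An edge from $u$ to $Q$ weighs at most $1$, and an edge from $u$ to $\mathcal N\setminus Q$ weighs at most $t$. Therefore
$$
w'(N)\le w(N^-)+|Q\cap V(N)|+t\,\mathbf 1\{u\in V(N)\}.\tag{8}
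$$

The resulting upper bound $W(G_\gamma)+|Q|+t$ is attained by two matchings. The first is whichever of $M_0,M_1$ contains $e_j$. The second is the other one, with an edge of weight $t$ from $u$ to $\mathcal N\setminus Q$ added if $t>0$. Exactly one of them contains $e_0$. So the cavity path of $(G,w')$ belongs to $\gamma^+$, and
$$z_i'=z_i+\mathbf 1\{p_i\in Q\}\quad(i<j),\qquad z_j'=t.$$

Apply (8) to matchings that miss $p_k$. If $k<j$, the new bonus of $p_k$ in $\hat G$ is at least $B(p_k;\hat G_\gamma)+\mathbf 1\{p_k\in Q\}$. If $k=j$, it is at least $t$. In both cases $\xi_k(G,w')\le\eta$. At most $2D$ of the edges $e_1,\dots,e_{k-1}$ have changed weight, so $Y_k$ has decreased by a factor of at most $4^D$.

Finally, split according to the value of $Q$, which has at most $2^D$ possibilities, and condition on the weights from $u$ to $\mathcal N$. The map $w\mapsto w'$ is then a translation of at most $D^2$ coordinates by amounts in $[0,2]$. By (R2), the density at $w$ is at most $K^{D^2}$ times the density at $w'$. The lemma follows with $C_1=F(1)^{-D}8^DK^{D^2}$. ∎

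*Proof of Theorem 1(a).* A path belongs to $\gamma^+$ for at most two paths $\gamma$. So (7) and Lemma 6 give
$$S_k(\eta+h)-S_k(\eta)\le2C_1D^2K^2h\,S_k(\eta+h).$$
With $h=(4C_1D^2K^2)^{-1}$, this says $S_k(\eta+h)\le2S_k(\eta)$. Iterate $\lceil\Lambda/h\rceil$ times, and then use (6) and Lemma 6. We obtain
$$
S_k(\Lambda)\le C_2\,\mathbb E\big[Y_k(P);\ L\in\{k,k+1\}\big],\tag{9}
$$
where $C_2\ge1$ does not depend on $G$, $k$ or $\theta$.

Let $\ell$ be the number of light edges of $P$. If $e_k$ is light, then $\xi_k\le\Lambda$ by Lemma 4. Summing (9) over $k\ge1$ therefore gives
$$
\frac{\mathbb E\theta^\ell-1}{\theta-1}
=\mathbb E\sum_{k\le L:\ e_k\text{ light}}Y_k(P)
\le\sum_kS_k(\Lambda)\le2C_2\,\mathbb E\theta^\ell .
$$
Take $\theta=1+1/(4C_2)$. Since $G$ is finite, $\mathbb E\theta^\ell<\infty$, and we conclude that $\mathbb E\theta^\ell\le2$.

By (3), the probability that some path of length $n$ from $o$ has at least $n/2$ heavy edges is at most $(2D)^nq^{n/2}\le e^{-n}$. Hence
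$$\mathbb P(L\ge n)\le e^{-n}+2\theta^{-n/2}.\qquad∎$$

## 5. Nearly optimal paths

Call a path $\gamma=(p_0=o,\dots,p_{2n})$ *alternating for $(G,o)$* if its edges are positive and $e_2,e_4,\dots,e_{2n}\in M(G-o)$. Its *loss* is the cost of forcing its odd edges into the matching:
$$
R(\gamma)=W(G)-\sum_{i=1}^nw(e_{2i-1})-W\big(G-\{p_0,\dots,p_{2n-1}\}\big)\ \ge0.
$$

**Proposition 7.** *There are $\delta,c,C>0$ such that, for all $G$, $o$ and $n\ge1$, the probability that some alternating path of length $2n$ has loss at most $\delta$ is at most $Ce^{-cn}$.*

*Proof.* Fix $a>0$ with $f(a)>0$. Let $\kappa\in(0,1/2)$ be small, and put $\delta=\kappa a$. Fix a path $\gamma$ of length $2n$ from $o$, and let $\mathcal A_\gamma$ be the event that it is alternating with loss at most $\delta$. Put
$$\Gamma=\{p_0,\dots,p_{2n-1}\},\qquad H=G-\Gamma,\qquad b=B(p_{2n};H).$$
Define
$$
w^*(e)=\begin{cases}
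a,& e\in\{e_1,\dots,e_{2n-1}\},\\
b,& e=e_{2n},\\
\min(w(e),0),& e\text{ is any other edge meeting }\Gamma,\\
w(e),& e\in E(H),
\end{cases}
$$
and let $w'=(1-\kappa)w+\kappa w^*$.

*On $\mathcal A_\gamma$, the cavity path for $w'$ begins with $\gamma$.* By the choice of $b$, every matching $N$ satisfies
$$
w^*(N)\le a\,|N\cap\{e_1,\dots,e_{2n-1}\}|+W(H).\tag{10}
$$
The matching $M(G-o)$ consists of $e_2,e_4,\dots,e_{2n}$ and $M(H-p_{2n})$. Its $w^*$-weight is $a(n-1)+W(H)$, which is optimal in $G-o$ by (10). So it is still optimal in $G-o$ for $w'$.

Let $N_0$ consist of the odd edges of $\gamma$ and $M(H)$. If a matching $N$ omits an odd edge of $\gamma$, then (10) gives $w^*(N)\le w^*(N_0)-a$. Hence
$$w'(N_0)-w'(N)\ge-(1-\kappa)\delta+\kappa a>0.$$
So the $w'$-optimal matching of $G$ contains every odd edge of $\gamma$. This proves the claim.

*The cost of the change of weights.* Given the weights in $H$, the map $w\mapsto w'$ is injective on $\mathcal A_\gamma$ and acts coordinatewise. It fixes non-positive weights and keeps positive weights positive. For an edge $e$ meeting $\Gamma$, the change-of-variables factor is
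$$J_e=\frac{f(w(e))}{(1-\kappa)f(w'(e))}\quad\text{if }w(e)>0,\qquad J_e=1\quad\text{otherwise}.$$
On $\mathcal A_\gamma$, optimality of $M(G-o)$ gives $w(e_{2n})\ge b$. So $J_{e_{2n}}\le2K$ by (R1).

Let $J_\gamma$ be the product of the remaining factors. There are at most $2Dn$ of them, they are independent, and each is one of two fixed functions of $w(e)$. For each, either $w'(e)\le w(e)$ or $w'(e)\le a$. So by (R1) each factor is at most $2\max(K,K^2/f(a))$.

For $\alpha\in\{0,a\}$, the function $x\mapsto f((1-\kappa)x+\kappa\alpha)$ tends to $f$ in $L^1(0,\infty)$ as $\kappa\to0$. Thus $J_e\to1$ in probability. By boundedness, $\mathbb EJ_e^s\to1$ for every fixed $s>0$.

By Theorem 1(a), there is $c_0>0$ with $\mathbb P(L\ge2n)\le Ce^{-2c_0n}$. Choose $s$ so that $D^2e^{-sc_0}\le e^{-2}$. Then choose $\kappa$ so that $\mathbb EJ_e^s\le e^{1/(2D)}$. Markov's inequality gives
$$\sum_\gamma\mathbb P(J_\gamma>e^{c_0n})\le D^{2n}e^{-sc_0n}e^n\le e^{-n}.$$
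By the claim and the change of variables,
$$\mathbb P(\mathcal A_\gamma,\ J_\gamma\le e^{c_0n})\le2Ke^{c_0n}\,\mathbb P(P\text{ begins with }\gamma).$$
The events on the right are disjoint, and their union is $\{L\ge2n\}$. Hence
$$\sum_\gamma\mathbb P(\mathcal A_\gamma)\le e^{-n}+2KCe^{-c_0n}.\qquad∎$$

## 6. Proof of Theorem 1(b)

Call an alternating path $(p_0,\dots,p_{2n})$ *competitive* if its odd edges form a maximum weight matching of the path $(p_0,\dots,p_{2n-1})$.

**Proposition 8.** *For all $G$, $o$ and $n\ge1$, the probability that there is a competitive alternating path of length $2n$ is at most $Ce^{-cn}$.*

*Proof.* Given such a path, put $G_i=G-\{p_0,\dots,p_{2i-1}\}$. For $1\le i<j\le n$, the segment from $p_{2i}$ to $p_{2j}$ is alternating for $(G_i,p_{2i})$. Its loss there is
$$R(i,j)=W(G_i)-\sum_{t=i}^{j-1}w(e_{2t+1})-W(G_j).$$
These losses are nonnegative and add over consecutive segments.

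The graph $G_i$ is contained in $G_{i-1}-p_{2i-2}$, where the restriction of $M(G-o)$ is optimal. Therefore
$$W(G_i)\le\sum_{t=i}^jw(e_{2t})+W(G_j).$$
Competitiveness gives $\sum_{t=i}^{j-1}w(e_{2t+1})\ge\sum_{t=i+1}^{j-1}w(e_{2t})$. Combining the two inequalities,
$$
R(i,j)\le w(e_{2i})+w(e_{2j}).\tag{11}
$$

Take $\delta$ and $c$ from Proposition 7. Fix integers $\tau>2\Lambda/\delta$ and $\lambda\ge2$ with $D^2e^{-c(\lambda-1)}\le e^{-1}$. Put $m=\lfloor n/(2\lambda^\tau)\rfloor$. We may assume $m\ge1$.

By (3), outside an event of probability at most $D^{2m}q^m+D^{2n}q^{n/2}\le2e^{-m}$, every path of length $2n$ from $o$ has light edges $e_{2i}$ and $e_{2j}$ with $1\le i\le m$ and $n/2<j\le n$. For a competitive path, (11) then gives $R(m,m\lambda^\tau)\le2\Lambda$. So
$$R(i,\lambda i)\le\delta\quad\text{for some } i\in\{m,m\lambda,\dots,m\lambda^{\tau-1}\}.$$

For a given $i$ there are at most $D^{2i}$ choices of $(p_0,\dots,p_{2i})$. Each choice determines a nonrandom rooted graph $(G_i,p_{2i})$, to which Proposition 7 applies. The probability for this $i$ is thus at most
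$$D^{2i}\,Ce^{-c(\lambda-1)i}\le Ce^{-m}.$$
The total probability is at most $(2+C\tau)e^{-m}$, and $m$ grows linearly in $n$. ∎

*Proof of Theorem 1(b).* We may assume $r\ge3$. Suppose that $e\in M(G)\triangle M(G-A)$, where $A$ is at distance at least $r$ from $e$. The component of this difference containing $e$ meets $A$, since otherwise switching it would improve one of the two matchings. So it is a path with an endpoint in $A$.

Follow this path towards that endpoint, starting with $e$. One of the first two edges belongs to $M(G)$. Call it $vo$, traversed from $v$ to $o$. At least $r-1$ edges follow it.

Let $n=\lfloor(r-1)/2\rfloor$. Since $M(G-v-o)=M(G)\setminus\{vo\}$, the next $2n$ edges form an alternating path for $(G-v,o)$. Its odd edges belong to $M(G-A)$, so they form an optimal matching of the vertices they cover. The path is therefore competitive.

The existence of such a path does not refer to $A$. There are at most $2D$ choices of $(v,o)$, so Proposition 8 completes the proof. ∎

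## 7. Proof of Theorem 2

We first note that bonuses are local when the law is regular. Let $H$ be a finite graph with root $o$, and let $A$ range over vertex sets at distance at least $r$ from $o$. Suppose that $|P(H)|\le s$. Suppose also that deleting $A$ changes neither $M(H)$ nor $M(H-o)$ on any edge with an end within distance $s$ of $o$. Then $P(H-A)=P(H)$, and by (2) the bonus of $o$ is unchanged. So Theorem 1 gives
$$
\mathbb P\big(\exists A:\ B(o;H-A)\ne B(o;H)\big)\le Ce^{-cs}+CD^{s}e^{-c(r-s)}.\tag{12}
$$
With $s=\lfloor\sqrt r\rfloor$, this tends to $0$ uniformly in $H$ and $o$.

Now let $F$ be admissible. Then $f$ is positive near $0$ and bounded on each interval $[\varepsilon,\infty)$. So for small $\varepsilon>0$, the shifted weights $w-2\varepsilon$ have a regular law. Let $B^\varepsilon$ denote their bonuses.

The quantities $B^\varepsilon+\varepsilon$ satisfy recursion (1) for the original weights, with the entry $0$ replaced by $\varepsilon$. Induction on the number of vertices gives, in every finite graph,
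$$
|B^\varepsilon+\varepsilon-B|\le\varepsilon.\tag{13}
$$

For an edge $e=uv$, let $G\setminus e$ denote $G$ with this edge deleted, and put
$$T(G)=W(G\setminus e)-W(G-u-v)=B(u;G\setminus e)+B(v;G-u).$$
This threshold is nonnegative and independent of $w(e)$. Moreover, $e\in M(G)$ if and only if $w(e)>T(G)$.

Apply (12) to the shifted weights in $G\setminus e$ and in $G-u$, and then use (13). With probability tending to $1$ as $r\to\infty$, uniformly in $G$ and $e$,
$$|T(G-A)-T(G)|\le4\varepsilon\quad\text{for every $A$ at distance at least $r$ from $e$}.$$
On this event, the state of $e$ can depend on $A$ only if $w(e)>0$ and $|w(e)-T(G)|\le4\varepsilon$. Hence
$$\limsup_{r\to\infty}\varrho_F(r)\le\sup_t\ \mathbb P\big(w(e)>0,\ |w(e)-t|\le4\varepsilon\big).$$
The right side tends to $0$ with $\varepsilon$, because $F$ has no positive atom. ∎

## 8. Proof of Corollary 3

Let $H_r(e)$ be the subgraph induced on the vertices within distance $r$ of $e$. Let $M$ be a ground state of a finite or infinite graph, and let $A$ be the set of vertices of $H_r(e)$ that $M$ matches to the outside. Then $M$ restricts to $M(H_r(e)-A)$. Therefore
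$$
\mathbb P\big(\text{some ground state disagrees with }M(H_r(e))\text{ at }e\big)\le\varrho_F(r).\tag{14}
$$

**(a)** By compactness, the optimal matchings along an exhaustion have limit points, and each limit point is a ground state. By (14) and Theorem 2, almost surely all ground states agree on every edge.

**(b)** By (14), the finite matchings and the limiting ground state are approximated by the same local rule, with error probability at most $\varrho_F(r)$ for each edge. For fixed $r$, the outputs of this rule converge locally in law. Now let $r\to\infty$.

**(c)** Let $G$ have edges $e_1,\dots,e_m$, with weights $w_i$. Let $T_i$ and $T_i^r$ be the thresholds of $e_i$ in $G$ and in $H_r(e_i)$. Put
$$\beta_i=W(G)-W(G\setminus e_i)=(w_i-T_i)_+,\qquad \beta_i^r=(w_i-T_i^r)_+ .$$

*The variance is at least linear.* Choose $s>0$ with $F(s)>0$ and $F(2s)<1$. If all edges adjacent to $e_i$ weigh at most $s$, then $T_i\le2s$. So the function $x\mapsto\mathbb E[W(G)\mid w_i=x]$ is nondecreasing, with slope at least $F(s)^{2D}$ for $x>2s$. By orthogonality,
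$$\operatorname{Var}W(G)\ge\sum_i\operatorname{Var}\big(\mathbb E[W(G)\mid w_i]\big)\ge m\,F(s)^{4D}\operatorname{Var}\big((w_1-2s)_+\big)\ge cm.$$

*Local approximation.* The quantity $|\beta_i-\beta_i^r|$ is the length of the part of $(0,w_i)$ lying between the two thresholds. By (14), $w_i$ itself lies between them with probability at most $\varrho_F(r)$. For $\varepsilon\le x\le b$, admissibility gives $F(b)-F(x)\le K_\varepsilon b f(x)$. Hence
$$\mathbb E\big[|\beta_i-\beta_i^r|;\ w_i\le b\big]\le\varepsilon+K_\varepsilon b\,\varrho_F(r).$$
Since also $|\beta_i-\beta_i^r|\le(w_i)_+$, it follows that $\alpha_r=\sup_{G,i}\mathbb E(\beta_i-\beta_i^r)^2$ tends to $0$.

Let $\mathcal F_i=\sigma(w_1,\dots,w_i)$ and $d_i=\mathbb E[\beta_i\mid\mathcal F_i]-\mathbb E[\beta_i\mid\mathcal F_{i-1}]$. Define $d_i^r$ in the same way from $\beta_i^r$. Then $W(G)-\mathbb EW(G)=\sum_id_i$. Orthogonality of martingale differences gives
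$$\mathbb E\Big(\sum_id_i-\sum_id_i^r\Big)^2\le\alpha_rm.$$

*Normal approximation.* Fix a large $r$. The variables $d_i^r$ are centred and have bounded third absolute moments. Their sum has variance at least $cm/2$. Each depends only on the weights in $H_r(e_i)$, so they have a dependency graph of bounded degree. Under these conditions, the standardized sum is within $O(m^{-1/2})$ of $N(0,1)$ in Kolmogorov distance [3, Theorem 2.7]. Let $m\to\infty$ and then $r\to\infty$.

**(d)** Resampling the weight of $uv$ does not change $M(G-u)$. So the old and new optimal matchings differ only on the union of two cavity paths from $u$. Each has bounded expected length by Theorem 1(a). Resampling the $k$ weights one at a time proves the first claim. The second follows from (14), Theorem 1(b) and a union bound over the edges. ∎

**Remark (monomer weights).** Suppose, as in [9], that an unmatched vertex $v$ earns a weight $x_v$. This is equivalent to replacing $w(uv)$ by $w(uv)-x_u-x_v$. Theorem 1 holds uniformly over all deterministic $x_v\in[0,x^*]$, provided that $F(2x^*)<1$. Indeed, the one-edge estimates used in Sections 4 and 6 are preserved when a law is shifted to the left. In Section 5, choose $a$ with $f(2x^*+a)>0$; the $L^1$ convergence used there is uniform over bounded shifts. By conditioning, the $x_v$ may also be random and independent of the edge weights.
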